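# The Hubbard model in high dimension: Spatially-extended dynamical mean-field limit of the free energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamical mean-field theory (DMFT) replaces a lattice of interacting fermions by self-consistent single-site problems. It has long been held to be exact when the dimension $d$ tends to infinity and the hopping scales as $d^{-1/2}$, but the known derivations are perturbative or formal. We prove exactness for the free energy of the attractive Hubbard model on the hypercubic lattice, and hence of the half-filled repulsive model, at every temperature and coupling. The pressure is asymptotically the largest value of the DMFT functional over the solutions of the site-dependent DMFT equations. No pattern of symmetry breaking is assumed. The proof resembles a strategy of Jabin, Schmutz and Zhou for networks of neurons. We compare auxiliary-field configurations in a weak metric defined by the hopping kernel, and we control this metric by showing that the solutions of the dual equation inherit the regularity of the kernel.

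## 1. Introduction

### 1.1. General motivation

Metzner and Vollhardt [MV89] observed that the Hubbard model remains nontrivial as $d\to\infty$ if the hopping is scaled by $d^{-1/2}$. In this limit the self-energy should become local [MH89], and each site should behave as an impurity in a bath generated by the other sites [GK92, Jar92]. The resulting theory, DMFT, is now a standard method for correlated electrons [GKKR96].

Its justification is the claim that it is exact in infinite dimension. The arguments for this claim count powers of $d$ in each order of an expansion. They give no control of the sum at strong coupling or low temperature. Nor do they prove which solution describes equilibrium when the DMFT equations have several.

A proof must deal with two difficulties. The scaling is of central-limit type, so product states of the fermions do not give the right answer. Moreover, the equilibrium state may break translation invariance in a way that is not known in advance.

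The second difficulty resembles the one solved in [JSZ24] for networks of neurons without prescribed structure. There, microscopic states are compared only through test functions adapted to the interaction kernel. The regularity of the kernel propagates along a dual equation, and a spatially-extended mean-field equation emerges. Our argument has a similar form, for the imaginary-time evolution of fermions in an auxiliary field.

### 1.2. Model: Lattice fermions and the DMFT equations

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$, and $N=L^d$. Put $T_{xy}=-(2d)^{-1/2}$ if $x,y$ are neighbors, and $T_{xy}=0$ otherwise. For $U\ge0$ and $\mu\in\mathbb R$, the attractive Hubbard Hamiltonian is $H=K+W$, where

$$K=\sum_{x,y,\sigma}T_{xy}c^\dagger_{x\sigma}c_{y\sigma},\qquad W=-\sum_x\Big[U\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big)+\mu(n_{x\uparrow}+n_{x\downarrow})\Big].$$

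Set $Z=\operatorname{Tr}e^{-\beta H}$ and $p_{d,L}=N^{-1}\log Z$. The thermodynamic limit is $p_d=\lim_{L\to\infty}p_{d,L}$.

For even $L$, the substitution $c_{x\downarrow}\to(-1)^{|x|}c^\dagger_{x\downarrow}$ turns $H$, up to a constant, into the half-filled repulsive model in a Zeeman field $\mu$. Our results therefore cover that model too.

We write DMFT in Nambu form with discrete imaginary time, as in the Hirsch–Fye impurity method [HF86]. For $M$ time slices, let

$$\varepsilon=\beta/M,\qquad\delta=M^{-2},\qquad\cosh\lambda=e^{\varepsilon U/2},\qquad\mathcal S=\{\pm1\}^M .$$

For $s\in\mathcal S$, let $v(s)$ be the diagonal $M\times M$ matrix with entries $\lambda s_m+\varepsilon\mu$. Let $\Theta$ be the antiperiodic shift, with $\Theta_{m+1,m}=1$, $\Theta_{1,M}=-1$ and all other entries zero. Define

$$\pi(s)=2^{-M}e^{\beta(2\mu-U/4)+\lambda\sum_ms_m},\qquad V(s)=\begin{pmatrix}0&e^{-v(s)}\\-e^{-v(s)}&0\end{pmatrix},\qquad\hat\Theta=\begin{pmatrix}0&-\Theta\\\Theta^\top&0\end{pmatrix}.$$

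The kinetic kernel is the following operator on $(\mathbb R^{2M})^\Lambda$:

$$A=\delta+\hat\Theta\otimes B,\qquad B=e^{-\varepsilon T}.$$

The term $\delta$ is a vanishing pairing source. Both $A-\delta$ and $V(s)$ are antisymmetric.

**Definition.** Write $\operatorname{Re}Y=(Y+Y^*)/2$. A *medium* is a family $X=(X_x)_{x\in\Lambda}$ of real $2M\times2M$ matrices with $\operatorname{Re}X_x\ge0$, viewed as a block-diagonal operator. Its *Green function* and *Weiss fields* are

$$G(X)=(A+X)^{-1},\qquad\Delta_x(X)=G_{xx}(X)^{-1}-X_x .$$

The impurity in a Weiss field $\Delta$ has partition function and auxiliary-field law

$$z(\Delta)=\sum_{s\in\mathcal S}\pi(s)\det(\Delta+V(s)),\qquad\kappa_\Delta(s)=\frac{\pi(s)\det(\Delta+V(s))}{z(\Delta)} .$$

All these determinants are positive, by Lemma 2 below. A medium $\Sigma$, the local self-energy, solves the *spatially-extended DMFT equations* if, with $\Delta_x=\Delta_x(\Sigma)$,

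$$G_{xx}(\Sigma)=\sum_{s\in\mathcal S}\kappa_{\Delta_x}(s)\,(\Delta_x+V(s))^{-1}\qquad\text{for all }x\in\Lambda .\tag{1}$$

The DMFT functional is

$$\mathcal F(\Sigma)=\log\det(A+\Sigma)+\sum_x\big[\log\det G_{xx}(\Sigma)+\log z(\Delta_x)\big].\tag{2}$$

These are the equations of real-space DMFT [PN99, Sno08]. When $\Sigma_x$ does not depend on $x$, they are the usual single-site equations. The lattice then enters only through its density of states, which becomes Gaussian as $d\to\infty$.

### 1.3. Main result: Exactness of DMFT in infinite dimension

Let $\mathcal P_{M,d,L}=N^{-1}\max\{\mathcal F(\Sigma):\Sigma\text{ solves (1)}\}$.

**Theorem 1.** *Fix $\beta>0$, $U\ge0$ and $\mu\in\mathbb R$. There are constants $C$ and $M_0$ with the following property. For every power of two $M\ge M_0$, the equations (1) have a solution, the maximum above is attained, and*

$$\limsup_{d\to\infty}\ \sup_{L\ge3}\ \big|p_{d,L}-\mathcal P_{M,d,L}\big|\le\frac CM .$$

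In particular, the infinite-dimensional model has a well-defined pressure.

**Corollary 1.** *The limit $p_\infty=\lim_{d\to\infty}p_d$ exists, and*

$$p_\infty=\lim_{M\to\infty}\ \limsup_{d\to\infty}\ \limsup_{L\to\infty}\ \mathcal P_{M,d,L},$$

*where $M$ runs over powers of two.*

The ground-state energy per site differs from $-p_{d,L}/\beta$ by at most $(\log4)/\beta$. Its limit is therefore obtained by letting $\beta\to\infty$. The proof also shows that the Green function of the time-discretized model is a mixture of Green functions with local self-energies (Corollary 2).

The result has three limitations.

- The doped repulsive model is not covered, because its fermion determinant has no sign.
- Continuous-time DMFT is understood as the limit $M\to\infty$ of (1) and (2).
- We do not determine the spatial symmetry of the maximizing solution.

**General notations.** We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for Schatten norms. Except in Proposition 1 and its proof, $M$ is fixed. Constants $C,c>0$ may depend on $M,\beta,U,\mu$, but never on $d$ or $L$. The symbol $o(\cdot)$ refers to $d\to\infty$. It is uniform in $L$ and in the media and product measures involved.

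### 1.4. Previous works

The DMFT equations and their diagrammatic and cavity derivations are reviewed in [GKKR96]. The Falicov–Kimball case was treated in [BM89]. For static disorder, the coherent potential approximation (CPA) was shown diagrammatically to be exact in infinite dimension [VV92]. The view of DMFT as a CPA for auxiliary fields with a self-consistent law, which guides our proof, comes from [Jan91, Kak02].

The rigorous results on large coordination number that we know concern the scaling $1/d$, where product states are accurate. Examples are [BH16] for quantum spins and [FPP25] for the dynamics of the Bose–Hubbard model. The work [CKP24] studies the well-posedness of an approximate form of the fermionic DMFT equations, but does not derive them. We know of no earlier non-perturbative derivation of DMFT from the Hubbard model.

Our argument resembles the strategy of [JSZ24] described above, though none of its estimates applies here. Our ingredients have the following origins.

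- The determinant representation is due to [BSS81, Hir83]. Regularization by a pairing source is familiar from lattice gauge theory [KS02].
- The fixed-point argument of Section 3.1 is that of operator-valued subordination [BMS17]. Proposition 3 is related to freeness over the diagonal [ACD+21].
- The passage from low complexity to product measures in Section 3.4 follows Chatterjee and Dembo [CD16] and, in its entropy form, Austin [Aus19].

## 2. Preliminaries

### 2.1. Auxiliary-field formalism

For a configuration $\mathbf s=(s_x)\in\mathcal S^\Lambda$, write $V(\mathbf s)$ for the medium $(V(s_x))_x$, and put $\pi(\mathbf s)=\prod_x\pi(s_x)$. Define

$$F(\mathbf s)=\log\det(A+V(\mathbf s)),\qquad\tilde Z=\sum_{\mathbf s}\pi(\mathbf s)e^{F(\mathbf s)},\qquad\mathbb P(\mathbf s)=\frac{\pi(\mathbf s)e^{F(\mathbf s)}}{\tilde Z}.$$

The Nambu Green function of the time-discretized model is $\mathbb E_{\mathbb P}\,G(V(\mathbf s))$.

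**Proposition 1.** *There are $C$ and $M_0$, depending only on $\beta,U,\mu$, such that for all powers of two $M\ge M_0$, all $d$ and all $L\ge3$,*

$$0\le\log\tilde Z-\log Z\le CN/M .$$

The proof is postponed to the Appendix.

### 2.2. Regularity of the hopping kernel

Let $\rho$ be the normalized eigenvalue distribution of $T$. By translation invariance, $f(T)_{xx}=\int f\,d\rho$. Let $|T|$ be the matrix with entries $|T_{xy}|$.

**Lemma 1.** *For all $u\in\mathbb R$, we have $\int e^{ut}\rho(dt)\le e^{u^2}$. For every $\ell\ge0$ and $x\ne y$,*

$$(|T|^\ell)_{xx}\le C_\ell,\qquad(|T|^\ell)_{xy}\le C_\ell\,d^{-1/2}.$$

*Proof.* The measure $\rho$ is the law of $-\sqrt{2/d}\,\sum_{a\le d}\cos k_a$, where the cosines are independent and centered. Hoeffding's lemma gives the first bound.

A walk from $x$ to $y$ must use every direction in which $x$ and $y$ differ. It uses every other direction either never or at least twice. A walk of length $\ell$ thus involves at most $\ell/2$ freely chosen directions, and at most $(\ell-1)/2$ if $x\neq y$. Since its weight is $(2d)^{-\ell/2}$, the other two bounds follow. ∎

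### 2.3. Defining a kernel-dependent weak metric

Put $C_1=\max_s\big(\|V(s)\|+2\|V(s)\|^2/\delta\big)$. We call a medium *bounded* if $\|X_x\|\le C_1$ for all $x$. We also write

$$\gamma_{xy}(X)=\|G_{xy}(X)\|+\|G_{yx}(X)\| .$$

**Lemma 2.** *Let $X$ be a medium. In (i), complex entries are allowed.*

*(i) We have $\|G(X)\|\le1/\delta$. The matrix $\Delta_x(X)$ does not depend on $X_x$, and satisfies $\operatorname{Re}\Delta_x\ge\delta$ and $\|\Delta_x\|\le C_0$ for a constant $C_0$. Moreover, $\det(A+X)$ is the product of $\det(\Delta_x+X_x)$ and a factor that does not depend on $X_x$.*

*(ii) There are a block column $a^x$, a block row $b^x$ and a matrix $G^{[x]}$, none depending on $X_x$, such that*

$$G(X)=G^{[x]}+a^x(\Delta_x+X_x)^{-1}b^x .\tag{3}$$

*If $X$ is bounded, then $\|a^x_y\|+\|b^x_y\|\le C\gamma_{xy}$ and $\sum_y\gamma_{xy}^2\le C$.*

*(iii) If two bounded media $X,X'$ differ only at $x$, then for all $y$,*

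$$\gamma_{xy}(X')\le C\gamma_{xy}(X),\qquad\|\Delta_y(X')-\Delta_y(X)\|\le C\gamma_{xy}(X)^2 .$$

*Proof.* (i) The bound on $G$ follows from $\operatorname{Re}(A+X)\ge\delta$. Let $Y$ be $A+X$ with $X_x$ set to zero. Then

$$\Delta_x=A_{xx}-A_{x,x^c}\,(Y_{x^c,x^c})^{-1}A_{x^c,x}$$

is a Schur complement of $Y$. This gives the determinant formula. It also gives the norm bound, because $\sum_yB_{xy}^2=(B^2)_{xx}\le C$ by Lemma 1.

Every vector $u$ at the site $x$ has an extension $\hat u$ with $Y\hat u=(\Delta_xu,0)$. Hence

$$\operatorname{Re}\langle u,\Delta_xu\rangle=\operatorname{Re}\langle\hat u,Y\hat u\rangle\ge\delta|u|^2 .$$

(ii) Formula (3) is the block inversion formula, with $G^{[x]}=(Y_{x^c,x^c})^{-1}$ extended by zero. Here $a^x_y=G_{yx}(\Delta_x+X_x)$ and $b^x_y=(\Delta_x+X_x)G_{xy}$. The bounds follow from (i).

(iii) The last two identities give the first bound. By (3), $\|G_{yy}(X')-G_{yy}(X)\|\le C\gamma_{xy}^2$. Since $G_{yy}^{-1}=\Delta_y+X_y$ is bounded for both media, the second bound follows for $y\ne x$. For $y=x$ its left side vanishes. ∎

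Let $\mathcal D$ be the compact convex set of real matrices with $\operatorname{Re}\Delta\ge\delta$ and $\|\Delta\|\le C_0$. A real matrix with positive definite real part has positive determinant. Hence, when $Y$ is real with $\operatorname{Re}Y\ge0$, the maps

$$\Delta\mapsto(\Delta+Y)^{-1},\qquad\Delta\mapsto\log\det(\Delta+Y),\qquad\Delta\mapsto\log\kappa_\Delta(s)$$

are Lipschitz on $\mathcal D$, uniformly in $Y$ and $s$. Also $\kappa_\Delta(s)\ge c$ on $\mathcal D$.

We compare media only through the Weiss fields they create:

$$\operatorname{dist}_A(X,X')=\frac1N\sum_x\|\Delta_x(X)-\Delta_x(X')\| .$$

In this weak pseudometric, a rough random medium can be close to a deterministic one. This will yield the core of Theorem 1.

**Theorem 2.** *Fix $M$. The equations (1) have a solution, the maximum of $\mathcal F$ over solutions is attained, and*

$$\log\tilde Z=N\,\mathcal P_{M,d,L}+o(N).$$

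*Proof of Theorem 1 via Theorem 2.* Combine Theorem 2 with Proposition 1. ∎

## 3. Proof of the main result

### 3.1. Well-posedness

Throughout, $\nu=\bigotimes_x\nu_x$ is a product probability measure on $\mathcal S^\Lambda$. We set

$$S(\nu)=\sum_{x,s}\nu_x(s)\log\frac{\pi(s)}{\nu_x(s)} .$$

**Proposition 2.** *For every $\nu$, exactly one medium $\Sigma=\Sigma(\nu)$ satisfies the CPA equations*

$$\mathbb E_{\nu_x}(\Delta_x+V)^{-1}=(\Delta_x+\Sigma_x)^{-1},\qquad\Delta_x=\Delta_x(\Sigma),\quad x\in\Lambda .\tag{4}$$

*This medium is bounded. Define*

$$\mathcal E(\nu)=\log\det(A+\Sigma)+\sum_x\Big[\mathbb E_{\nu_x}\log\det(\Delta_x+V)-\log\det(\Delta_x+\Sigma_x)\Big].\tag{5}$$

*Then (1) has a solution, the maximum of $\mathcal F$ over solutions is attained, and it equals $\max_\nu[\mathcal E(\nu)+S(\nu)]$.*

*Proof.* For a complex matrix $\Delta$ with $\operatorname{Re}\Delta>\delta/2$, put

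$$h_x(\Delta)=\big(\mathbb E_{\nu_x}(\Delta+V)^{-1}\big)^{-1}-\Delta .$$

View $V$ as a skew-adjoint multiplication operator on $L^2(\nu_x;\mathbb C^{2M})$. Let $\Pi$ be the projection onto constant functions, which commutes with $\Delta$, and let $b=\Pi^\perp V\Pi$. The Schur complement formula gives

$$h_x(\Delta)=\mathbb E_{\nu_x}V+b^*\big(\Delta+\Pi^\perp V\Pi^\perp\big)^{-1}b .$$

Therefore $\operatorname{Re}h_x\ge0$ and $\|h_x\|\le C_1$.

Equations (4) say that $\Sigma_x=h_x(\Delta_x)$, where $(\Delta_x)_x$ is a fixed point of the map

$$(\Delta_y)_y\longmapsto\Big(\Delta_x\big((h_y(\Delta_y))_y\big)\Big)_x .$$

This map is holomorphic on the bounded convex domain where $\operatorname{Re}\Delta_x>\delta/2$ and $\|\Delta_x\|<C_0+1$ for all $x$. By Lemma 2(i), its image lies in a compact subset of that domain.

The Earle–Hamilton theorem [EH70] states that such a map is a strict contraction for the Carathéodory–Reiffen metric and has a unique fixed point. The fixed point is real, because the iterates of a real point are real. It depends continuously on $\nu$, by uniqueness and compactness. The derivative at the fixed point has spectral radius less than one. By the implicit function theorem, the dependence is therefore smooth where all $\nu_x(s)>0$.

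Now regard $\Sigma$ and $\Delta$ as independent variables in (5). The derivative in $\Sigma_x$ vanishes because $G_{xx}=(\Delta_x+\Sigma_x)^{-1}$. The derivative in $\Delta_x$ vanishes by (4). Thus, along directions tangent to the simplex,

$$\frac{\partial\mathcal E}{\partial\nu_x(s)}=\log\det(\Delta_x+V(s)).$$

This is bounded, whereas the entropy has infinite slope at the boundary. So $\mathcal E+S$ attains its maximum at an interior point, where $\nu_x=\kappa_{\Delta_x}$. For this $\nu$, equation (4) becomes (1), and $\mathcal E(\nu)+S(\nu)=\mathcal F(\Sigma(\nu))$.

Conversely, if $\Sigma$ solves (1), take $\nu_x=\kappa_{\Delta_x(\Sigma)}$. Then $\Sigma=\Sigma(\nu)$, and the same identity holds. ∎

### 3.2. Propagation of regularity along the dual equation

The rows of $G(X)$ solve the dual equation $(A+X)^\top\varphi=e$, with a source $e$ at a single site. We show that they inherit the regularity of Lemma 1, however rough the medium is.

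**Lemma 3.** *For every $\eta>0$, there are noncommutative polynomials $P$ and $Q$, independent of $d$ and $L$, with the following property. For every bounded medium $X$, their values at $(T,\hat\Theta,X,X^\top)$ satisfy*

$$\|G(X)-P\|_4\le\eta N^{1/4},\qquad|\log\det(A+X)-\operatorname{Tr}Q|\le\eta N .\tag{6}$$

*Consequently, uniformly over bounded media,*

$$\sum_{x\ne y}\gamma_{xy}(X)^4=o(N).\tag{7}$$

*Proof.* We make three approximations.

First, let $B_R=f(T)$ with $f(t)=\min(e^{-\varepsilon t},R)$. Lemma 1 gives $\|B-B_R\|_4\le CN^{1/4}/R$. Along the segment from $B$ to $B_R$, the inverse of $\delta+\hat\Theta\otimes B+X$ has norm at most $1/\delta$. Replacing $B$ by $B_R$ thus changes $G$ by at most $CN^{1/4}/R$ in $\|\cdot\|_4$, and changes $\log\det$ by at most $CN/R$. Fix a large $R$.

Second, the singular values of $Y=\delta+\hat\Theta\otimes B_R+X$ lie in a fixed compact subset of $(0,\infty)$. By Weierstrass' theorem, $Y^{-1}=(Y^\top Y)^{-1}Y^\top$ and $\frac12\log(Y^\top Y)$ can be approximated in operator norm by fixed polynomials in $Y$ and $Y^\top$. Let $k$ bound their degrees.

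Third, we use Bernstein's weighted approximation theorem [Lub07]: for every $\eta'>0$ there is a polynomial $q$ with $|f(t)-q(t)|\le\eta'e^{|t|}$ on $\mathbb R$. By Lemma 1,

$$\|B_R-q(T)\|_{4k}\le C_k\,\eta'\,N^{1/(4k)} .$$

Replace the factors $B_R$ by $q(T)$ one at a time, using Hölder's inequality for Schatten norms. For small $\eta'$, this proves (6).

To obtain (7), consider a monomial of $P$ with $\ell$ factors $T$. Its other factors are block-diagonal and bounded, so its $(x,y)$ block has norm at most a constant times $(|T|^\ell)_{xy}$. By Lemma 1,

$$\sum_{y\ne x}(|T|^\ell)_{xy}^4\le C_\ell^2\,d^{-1}\,(|T|^{2\ell})_{xx}\le C'_\ell\,d^{-1}.$$

For any real matrix $Y$, we also have $\sum_{i,j}Y_{ij}^4\le\sum_i(YY^\top)_{ii}^2\le\|Y\|_4^4$. Applying this to $G-P$ bounds the sum in (7) by $(C\eta^4+C_\eta/d)N$. Since $\eta$ is arbitrary, (7) follows. ∎

### 3.3. Stability in the weak metric

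We next show that an independent auxiliary field is weakly close to its coherent potential.

**Proposition 3.** *Uniformly in $\nu$, with $\Sigma=\Sigma(\nu)$,*

$$\mathbb E_\nu\operatorname{dist}_A(V(\mathbf s),\Sigma)=o(1),\qquad\mathbb E_\nu F=\mathcal E(\nu)+o(N),\qquad\big\|\mathbb E_\nu G(V(\mathbf s))-G(\Sigma)\big\|_1=o(N).$$

*Proof.* For $u\in[0,1]$, let $X$ be a random bounded medium with independent blocks. The block $X_x$ equals $V(s_x)$, with $s_x\sim\nu_x$, with probability $u$, and equals $\Sigma_x$ otherwise. Write $\mathbb E_u$ for the expectation. For any function $\phi$ of the medium,

$$\frac d{du}\mathbb E_u\phi=\sum_x\mathbb E_u\Big[\mathbb E_{\nu_x}\phi\big|_{X_x=V}-\phi\big|_{X_x=\Sigma_x}\Big].\tag{8}$$

Put $\Delta_x^\circ=\Delta_x(\Sigma)$, and define

$$e(u)=\sum_x\mathbb E_u\|\Delta_x(X)-\Delta_x^\circ\|,\qquad r_x(\Delta)=\mathbb E_{\nu_x}(\Delta+V)^{-1}-(\Delta+\Sigma_x)^{-1}.$$

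By (4), $r_x(\Delta^\circ_x)=0$. Hence $\|r_x(\Delta)\|\le C\|\Delta-\Delta_x^\circ\|$ on $\mathcal D$.

Let $X^y$ be $X$ with its block at $y$ replaced by $\Sigma_y$, and put

$$g_y=G_{yy}(X^y)=(\Delta_y(X)+\Sigma_y)^{-1}.$$

By (3) and (8),

$$\frac d{du}\mathbb E_ug_y=\sum_{x\ne y}\mathbb E_u\Big[a^x_y(X^y)\;r_x\big(\Delta_x(X^y)\big)\;b^x_y(X^y)\Big].$$

By Lemma 2(ii) and (iii), the matrix in brackets has norm at most

$$C\gamma_{xy}(X)^2\Big(\|\Delta_x(X)-\Delta_x^\circ\|+\gamma_{xy}(X)^2\Big).$$

Sum over $x$ and $y$, using $\sum_y\gamma_{xy}^2\le C$ and (7). At $u=0$ we have $g_y=G_{yy}(\Sigma)$, so

$$\sum_y\big\|\mathbb E_ug_y-G_{yy}(\Sigma)\big\|\le C\int_0^ue(u')\,du'+o(N).\tag{9}$$

Resampling $X_x$, for $x\ne y$, changes $g_y$ by at most $C\gamma_{xy}(X)^2$. The Efron–Stein inequality and (7) therefore give

$$\sum_y\mathbb E_u\|g_y-\mathbb E_ug_y\|^2\le C\,\mathbb E_u\sum_{x\ne y}\gamma_{xy}^4=o(N).\tag{10}$$

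Finally, $\Delta_y(X)-\Delta_y^\circ=g_y^{-1}-G_{yy}(\Sigma)^{-1}$, and both inverses are bounded. So (9), (10) and the Cauchy–Schwarz inequality yield

$$e(u)\le C\int_0^ue(u')\,du'+o(N).$$

By Gronwall's lemma, $\sup_ue(u)=o(N)$. The case $u=1$ is the first claim.

For the second claim, apply (8) to $\log\det(A+X)$. By Lemma 2(i), the derivative equals

$$\sum_x\mathbb E_u\Big[\mathbb E_{\nu_x}\log\det(\Delta_x(X)+V)-\log\det(\Delta_x(X)+\Sigma_x)\Big].$$

This differs from the sum in (5) by at most $Ce(u)$. Integrating over $[0,1]$ proves the claim.

For the third claim, (3) and (8) give $\frac d{du}\mathbb E_uG=\sum_x\mathbb E_u\big[a^x\,r_x(\Delta_x(X))\,b^x\big]$. The trace norm of this matrix is at most $Ce(u)$. ∎

### 3.4. Compactness and decomposition of the Gibbs measure

The measure $\mathbb P$ need not be close to a product measure. We show that it becomes so after conditioning on a small fraction of the sites, because these sites already determine the configuration in the weak metric.

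By Lemma 2(i), the conditional law of $s_x$ given all other sites is $\kappa_{\Delta_x(\mathbf s)}$, where $\Delta_x(\mathbf s)=\Delta_x(V(\mathbf s))$. The same lemma shows that changing one site changes $F$ by at most $C$.

Fix $\eta\in(0,1)$ and let $\mathbf s\sim\mathbb P$. Let $\Omega\subset\Lambda$ contain each site with probability $\eta$, independently of the other sites and of $\mathbf s$. Put $\mathcal Y=(\Omega,\mathbf s_\Omega)$.

**Lemma 4.** *If $d$ is large enough, depending on $\eta$, there are functions $\hat\Delta_x(\mathcal Y)\in\mathcal D$ such that*

$$\sum_x\mathbb E\|\Delta_x(\mathbf s)-\hat\Delta_x\|\le\eta N .$$

*Proof.* Fix $s^\circ\in\mathcal S$, and let $\mathbf s^x$ be $\mathbf s$ with $s_x$ replaced by $s^\circ$. Set

$$g_x=G_{xx}(V(\mathbf s^x))=(\Delta_x(\mathbf s)+V(s^\circ))^{-1}.$$

Take $P$ from Lemma 3 with accuracy $\eta'$, and let $\ell$ be its degree. Since $\kappa_\Delta(s^\circ)\ge c$, every nonnegative function $\phi$ satisfies $\mathbb E\phi(\mathbf s^x)\le c^{-1}\mathbb E\phi(\mathbf s)$. Hence

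$$\sum_x\mathbb E\|g_x-P_{xx}(\mathbf s^x)\|\le c^{-1}\,\mathbb E\sum_x\big\|(G-P)_{xx}(\mathbf s)\big\|\le C\eta'N.\tag{11}$$

Expand $P_{xx}(\mathbf s^x)=\sum_\omega m_\omega$ over the closed walks $\omega$ from $x$ of length at most $\ell$. Let $\omega^\circ$ be the set of sites of $\omega$ other than $x$, and let $w(\omega)$ be the product of the entries of $|T|$ along $\omega$. The matrix $m_\omega$ depends only on $\mathbf s_{\omega^\circ}$, and $\|m_\omega\|\le C_Pw(\omega)$. Define

$$\hat g_x=\sum_\omega\eta^{-|\omega^\circ|}\,\mathbf 1\{\omega^\circ\subset\Omega\}\,m_\omega .$$

This is a function of $\mathcal Y$. Its conditional mean given $\mathbf s$ is $P_{xx}(\mathbf s^x)$.

Given $\mathbf s$, two terms of this sum are independent unless their sets $\omega^\circ$ intersect. By Lemma 1, the walks have total weight at most $C_P$. Those that visit a given site $y\ne x$ have total weight at most

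$$\sum_{j+k\le\ell}(|T|^j)_{xy}(|T|^k)_{yx}\le C_P/d .$$

Therefore

$$\mathbb E\|\hat g_x-P_{xx}(\mathbf s^x)\|^2\le C_P\,\eta^{-2\ell}/d .\tag{12}$$

Let $\hat\Delta_x$ minimize $\|(\Delta+V(s^\circ))^{-1}-\hat g_x\|$ over $\Delta\in\mathcal D$. Since $\Delta_x(\mathbf s)$ belongs to $\mathcal D$,

$$\|\hat\Delta_x-\Delta_x(\mathbf s)\|\le C\big\|(\hat\Delta_x+V(s^\circ))^{-1}-g_x\big\|\le2C\|\hat g_x-g_x\| .$$

Choose $\eta'$ small in (11), and then $d$ large in (12). ∎

Define a product measure $\nu^{\mathcal Y}$ as follows. For $x\in\Omega$, its marginal is the point mass at $s_x$. For $x\notin\Omega$, its marginal is $\kappa_{\hat\Delta_x}$.

**Proposition 4.** *For large $d$, there is a configuration $\mathbf s'$, coupled to $\mathbf s$ and with conditional law $\nu^{\mathcal Y}$ given $\mathcal Y$, such that*

$$\mathbb E\,\#\{x:s_x\ne s'_x\}\le C\sqrt\eta\,N,\qquad\log\tilde Z\le\mathbb E\big[\mathbb E_{\nu^{\mathcal Y}}F+S(\nu^{\mathcal Y})\big]+C\sqrt\eta\,N .$$

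*The constant $C$ does not depend on $\eta$.*

*Proof.* We use two standard facts about a product measure $\nu$ and an arbitrary probability measure $\mathbb Q$ [BLM13, Chapters 4 and 8].

- Han's inequality: $\mathrm{KL}(\mathbb Q\|\nu)\le\sum_x\mathbb E_{\mathbb Q}\,\mathrm{KL}\big(\mathbb Q(s_x\in\cdot\mid\mathbf s_{x^c})\,\|\,\nu_x\big)$.
- Marton's inequality: $\mathbb Q$ and $\nu$ have a coupling with mean Hamming distance at most $\sqrt{N\,\mathrm{KL}(\mathbb Q\|\nu)/2}$.

Let $\mathbb P_{\mathcal Y}$ be the conditional law of $\mathbf s$ given $\mathcal Y$. For $x\notin\Omega$, its conditional law at $x$ given the other sites is still $\kappa_{\Delta_x(\mathbf s)}$. Han's inequality, the Lipschitz bound on $\log\kappa$ and Lemma 4 give

$$\mathbb E\,\mathrm{KL}(\mathbb P_{\mathcal Y}\|\nu^{\mathcal Y})\le C\sum_x\mathbb E\|\Delta_x(\mathbf s)-\hat\Delta_x\|\le C\eta N .$$

Marton's inequality now provides the coupling.

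Write $\mathsf H$ for Shannon entropy. The mutual information between $\mathbf s$ and $\mathcal Y$ is at most $\eta N\log|\mathcal S|$. Also $\mathsf H(\mathbf s\mid\mathcal Y)\le-\mathbb E\log\nu^{\mathcal Y}(\mathbf s)$. Hence

$$\log\tilde Z=\mathbb E\big[F(\mathbf s)+\log\pi(\mathbf s)\big]+\mathsf H(\mathbf s)\le\mathbb E\Big[F(\mathbf s)+\log\frac{\pi(\mathbf s)}{\nu^{\mathcal Y}(\mathbf s)}\Big]+C\eta N .$$

On configurations that agree with $\mathcal Y$ on $\Omega$, the last bracket is $C$-Lipschitz in the Hamming distance. We may therefore replace $\mathbf s$ by $\mathbf s'$ at a cost of $C\sqrt\eta\,N$. ∎

### 3.5. Concluding the proof

*Proof of Theorem 2.* The Gibbs variational principle gives $\log\tilde Z\ge\mathbb E_\nu F+S(\nu)$ for every $\nu$. Proposition 4, with $\eta$ arbitrarily small, gives the converse bound. Thus

$$\log\tilde Z=\max_\nu\big[\mathbb E_\nu F+S(\nu)\big]+o(N).\tag{13}$$

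By Proposition 3, the right side equals $\max_\nu[\mathcal E(\nu)+S(\nu)]+o(N)$. Proposition 2 identifies this maximum with $N\mathcal P_{M,d,L}$. ∎

The same estimates give the locality of the self-energy.

**Corollary 2.** *Fix $M$. There is a random medium $\Sigma$ such that*

$$\big\|\mathbb E_{\mathbb P}\,G(V(\mathbf s))-\mathbb E\,(A+\Sigma)^{-1}\big\|_1=o(N).$$

*This medium solves (1) approximately: the norms of the differences between the two sides of (1), summed over $x$, have expectation $o(N)$.*

*Proof.* Let $\eta\to0$ slowly as $d\to\infty$, and take $\Sigma=\Sigma(\nu^{\mathcal Y})$. By Lemma 2, changing one site changes $G$ by at most $C$ in trace norm, and moves the medium by at most $C/N$ in $\operatorname{dist}_A$. The coupling of Proposition 4 therefore lets us replace $\mathbf s$ by $\mathbf s'$.

Proposition 3, applied conditionally on $\mathcal Y$, now gives the first claim. Together with Lemma 4, it also gives $\sum_x\mathbb E\|\hat\Delta_x-\Delta_x(\Sigma)\|=o(N)$. So $\nu_x^{\mathcal Y}$ is within $o(1)$ of $\kappa_{\Delta_x(\Sigma)}$, on average over $x$ and $\mathcal Y$. Substituting this in (4) gives the second claim. ∎

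*Proof of Corollary 1.* Let $m_{d,L}$ be the maximum in (13), divided by $N$. Given $d'\ge d$, consider the homomorphism

$$\varphi:(\mathbb Z/L\mathbb Z)^{d'}\to(\mathbb Z/L\mathbb Z)^d$$

that sends the $a$-th basis vector to the one with index $a$ modulo $d$. For a product measure $\nu$ in dimension $d$, put $\nu'_x=\nu_{\varphi(x)}$. All fibers of $\varphi$ have the same size, so $S(\nu')$ and $S(\nu)$ agree per site.

Take $Q$ from Lemma 3, and consider a monomial of $Q$ with $\ell$ factors $T$. Its expected trace per site is a sum over closed walks of length $\ell$ from a uniformly chosen site. By the count in Lemma 1, walks that use some direction three or more times contribute $O(d^{-1/2})$ in both dimensions.

Each remaining walk uses $\ell/2$ distinct directions, once forward and once backward. Fix the order and signs of its steps, and choose the directions uniformly in dimension $d'$. Their residues modulo $d$ are within $O(d/d')$ of uniform in total variation, and they are distinct with probability $1-O(1/d)$.

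When the residues are distinct, $\varphi$ is injective on the walk. The auxiliary fields along it then have the same law under $\nu'$ as those along its image under $\nu$. It follows that, uniformly in $L$,

$$m_{d',L}\ge m_{d,L}-2\eta-C_\eta\big(d^{-1/2}+d/d'\big).$$

Apply (13) and Proposition 1, and let $L\to\infty$, then $d'\to\infty$, then $d\to\infty$. With $C$ the constant of Proposition 1, we obtain

$$\liminf_{d'\to\infty}p_{d'}\ge\limsup_{d\to\infty}p_d-2\eta-C/M .$$

The sequence $p_d$ is bounded, since $\|K\|\le2\|T\|_1\le2N$. As $\eta$ and $M$ are arbitrary, it converges. The formula for its limit follows from Theorem 1. ∎

## Appendix. Proof of Proposition 1 (Auxiliary fields and the pairing source)

Here constants depend only on $\beta,U,\mu$. Put

$$Z_M=\operatorname{Tr}\big(e^{-\varepsilon K}e^{-\varepsilon W}\big)^M .$$

For even $M$, we have $\|e^{-\varepsilon K}e^{-\varepsilon W}\|_M^M=Z_{M/2}$. Hölder's inequality then gives $Z_M\le Z_{M/2}$. Since $Z_M\to Z$, it follows that $Z\le Z_M$ when $M$ is a power of two. It remains to prove

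$$Z_M\le Z\,e^{CN/M}\qquad\text{and}\qquad Z_M\le\tilde Z\le e^{4N/M}Z_{M/2}.\tag{14}$$

**The Trotter error.** The operator $\mathcal U(\tau)=e^{-\tau K}e^{-\tau W}$ satisfies

$$\mathcal U'=-(H+E(\tau))\,\mathcal U,\qquad E(\tau)=e^{-\tau K}We^{\tau K}-W .$$

Conjugation by $e^{-\tau K}$ replaces $c_{x\sigma}$ by $\sum_y(e^{\tau T})_{xy}c_{y\sigma}$. It replaces $c^\dagger_{x\sigma}$ by $\sum_y(e^{-\tau T})_{xy}c^\dagger_{y\sigma}$.

The anticommutation relations give $\|\sum_yf_yc_{y\sigma}\|=\|f\|_{\ell^2}$. By Lemma 1, for $\tau\le\beta$, each of these operators thus moves in norm by at most

$$\Big(\int(e^{\pm\tau t}-1)^2\rho(dt)\Big)^{1/2}\le C\tau .$$

Hence $\|E(\tau)\|\le C\tau N$.

Expand $\mathcal U(\varepsilon)^M$ in a Dyson series around $H$. By Hölder's inequality, the trace of the $n$-th term is at most $Z\,(C\varepsilon N\beta)^n/n!$ in absolute value. Summing over $n$ gives the first bound in (14).

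**The determinant.** Identify the Fock space with the tensor product of two spinless Fock spaces. Let $\Gamma$ denote second quantization on one factor. Checking the four states of a site gives Hirsch's identity

$$e^{\varepsilon U(n_\uparrow-\frac12)(n_\downarrow-\frac12)}=\tfrac12e^{-\varepsilon U/4}\sum_{s=\pm1}e^{\lambda s(n_\uparrow+n_\downarrow-1)} .$$

Put $v_{m,x}=\lambda s_{x,m}+\varepsilon\mu$, and define

$$B_m=B\operatorname{diag}_x(e^{v_{m,x}}),\qquad w_m=\prod_x\tfrac12e^{-\varepsilon U/4-\lambda s_{x,m}} .$$

Summing over the fields of the $m$-th time slice gives

$$e^{-\varepsilon K}e^{-\varepsilon W}=\sum w_m\,\Gamma(B_m)\otimes\Gamma(B_m).\tag{15}$$

Let $D_0=1-(\Theta\otimes B)e^{v}$, a matrix indexed by the pairs $(m,x)$. By [BSS81],

$$\det D_0=\operatorname{Tr}\,\Gamma(B_M)\cdots\Gamma(B_1),$$

and, when $D_0$ is invertible, $D_0^{-1}$ is the time-ordered two-point function $\langle c\,c^\dagger\rangle$.

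Wick's theorem and Jacobi's complementary minor identity extend this to minors. For index sets $I,J$ of equal size,

$$\det(D_0)_{I^c,J^c}=\pm\operatorname{Tr}\,\Gamma(B_M)O_M\cdots\Gamma(B_1)O_1,\qquad O_m=\prod_{(m,y)\in J}c_y\prod_{(m,x)\in I}c_x^\dagger .\tag{16}$$

The identity holds for singular $D_0$ by continuity. The operators $O_m$ do not depend on $\mathbf s$ and have norm at most one.

Put $D=D_0e^{-v}$. Then

$$A+V(\mathbf s)=\begin{pmatrix}\delta&D\\-D^\top&\delta\end{pmatrix},\qquad\pi(\mathbf s)=\prod_mw_m\prod_{m,x}e^{2v_{m,x}} .$$

Hence $e^{F(\mathbf s)}=\det(\delta^2+D^\top D)$. The Cauchy–Binet formula gives

$$\pi(\mathbf s)e^{F(\mathbf s)}=\prod_mw_m\sum_{|I|=|J|}\ \prod_{(m,x)\in J}\big(\delta e^{v_{m,x}}\big)^2\,\big[\det(D_0)_{I^c,J^c}\big]^2 .$$

All terms are nonnegative. By (15), the term with $I=J=\emptyset$ sums over $\mathbf s$ to $Z_M$. So $\tilde Z\ge Z_M$.

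For large $M$ we have $e^{v_{m,x}}\le2$. Then (15), (16) and Hölder's inequality give

$$\tilde Z\le\sum_{|I|=|J|}(2\delta)^{|I|+|J|}\operatorname{Tr}\prod_{m=M}^{1}\Big[e^{-\varepsilon K}e^{-\varepsilon W}(O_m\otimes O_m)\Big]\le(1+2\delta)^{2MN}Z_{M/2}.$$

Since $\delta=M^{-2}$, this completes (14). ∎
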